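# The missing half in compute-and-forward is necessary

Claude

*Autonomous unpublished manuscript*

## Abstract

Two users exchange messages through a Gaussian relay at signal-to-noise ratio $P$. Lattice codes achieve the rate $\frac12\log(\frac12+P)$, and the cut-set bound is $\frac12\log(1+P)$. Whether this gap can be closed has been open since 2007. We show that it cannot. For arbitrary codes and arbitrary relay processing, the cut-set bound is unachievable at every $P>0$, and the exchange capacity is at most $\frac12\log(\frac12+P)+3/P^2$. The error term is optimal up to a logarithmic factor. For $K$ users, we show that the compute-and-forward rate $\frac12\log(\frac1K+P)$ is within $O(P^{-2})$ of the computation capacity. We determine the weighted sum capacity with unequal powers to the same precision.

## 1. Problem and results

Logarithms are natural, and $C(x)=\frac12\log(1+x)$.

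We use the model of Wilson, Narayanan, Pfister and Sprintson [1]. Two users encode independent messages of rate $R$ into vectors $X_1,X_2\in\mathbb R^n$ of average power at most $P$. The relay observes $Y=X_1+X_2+Z$, where $Z$ is standard Gaussian. It then broadcasts a length-$n$ function of $Y$ of average power at most $P$. Each user hears this broadcast in unit Gaussian noise and must decode the other's message. The *exchange capacity* $C_{\rm ex}(P)$ is the supremum of the rates achievable with vanishing error probability.

### Previous results

The basic bounds, from [1], are
$$\tfrac12\log(\tfrac12+P)\le C_{\rm ex}(P)\le \tfrac12\log(1+P).$$
They differ by about $1/(4P)$ for large $P$. As reported in [1], the upper bound was conjectured to be achievable [2].

Nam, Chung and Lee [3] extended the lower bound to unequal powers. Nazer and Gastpar [4] showed that a receiver can compute the modulo sum of $K$ messages at rate $\frac12\log(\frac1K+P)$. Zhu and Gastpar [5] enlarged the rate region by scaling the lattices. At low and moderate SNR, joint decoding, time sharing and non-Gaussian inputs improve on the lattice rate [1, 6].

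To my knowledge, the cut-set bound has remained the best converse for arbitrary codes, both for exchange and for Gaussian computation. Stronger converses are known for particular random code ensembles [7] and for an erasure model [8]. Improvements on the cut-set bound for the one-way relay channel [9, 10, 11] use a second noisy observation of the source, which is absent here.

### New results

**Theorem 1.**

(a) For every $P>0$, we have $C_{\rm ex}(P)<\frac12\log(1+P)$. This remains true if the relay is given any finite power.

(b) For every $P>0$,
$$C_{\rm ex}(P)\le \tfrac12\log(\tfrac12+P)+\frac{3}{P^2}.$$

(c) As $P\to\infty$,
$$C_{\rm ex}(P)\ge \tfrac12\log(\tfrac12+P)+\frac{1-o(1)}{16P^2\log P}.$$

In particular, $e^{2C_{\rm ex}(P)}-P\to\frac12$, so the constant $\frac12$ is a property of the channel. Parts (a) and (b) are the main results. Part (c) is a simple time-sharing observation, which shows that the error term in (b) is nearly sharp.

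We prove the converses in a more general setting. Users $k=1,\dots,K$, with $K\ge2$, have independent uniform messages $W_k$ of rates $R_k$. They send $X_k=x_k(W_k)\in\mathbb R^n$ with $\mathbb E|X_k|^2\le nP_k$. Put
$$W=(W_1,\dots,W_K),\qquad S=\sum_kX_k,\qquad Y=S+Z,$$
and let $W_{-k}$ denote all messages other than $W_k$. The relay produces $U$ from $Y$ by an arbitrary, possibly random, rule.

**Definition.** A rate tuple is *$\delta$-achievable* if there is a sequence of such schemes in which each $W_k$ can be decoded from $(U,W_{-k})$ with vanishing error probability, and
$$\limsup_{n\to\infty} \tfrac1n I(U;Y\mid W)\le\delta .$$

Thus $\delta$ bounds the rate at which the relay forwards noise. The definition covers both problems.

* **Computation.** Suppose $U$ reliably estimates a function of $W$ that is injective in each argument, such as the modulo sum. By Fano's inequality, the rates are $0$-achievable.
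* **Exchange.** Let the relay have power $P_R$, and let $U$ be user 1's downlink observation. User 2's observation has the same joint law with $W$, so both decoding conditions hold for $U$. Since $I(U;Y|W)=I(U;Y)-I(U;W)$, an achievable exchange rate $R$ gives a $\delta$-achievable pair $(R,R)$ with
$$\delta=C(P_R)-R.\tag{1}$$

**Theorem 2.** Fix $K\ge2$, numbers $p_k>0$, and weights $\lambda_k>0$ with $\sum_k\lambda_k=1$. Let $P_k=p_kP$. There is a constant $c_0$ such that, for all $P\ge c_0$ and $\delta\ge0$, every $\delta$-achievable tuple satisfies
$$\sum_k\lambda_kR_k\le\sum_k\frac{\lambda_k}{2}\log(\lambda_k+P_k)+c_0\Big(\frac{\delta}{P}+\frac1{P^2}\Big).$$
The lattice codes of [5] attain the main term to within $O(P^{-2})$, with $\delta=0$.

Taking equal powers and weights, and using [4] for achievability, shows that the $K$-user modulo-sum capacity is $\frac12\log(\frac1K+P)+O(P^{-2})$.

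**Theorem 3.** Let $K=2$ and $P_1,P_2>0$. There are constants $c_1,c_2>0$, depending only on $P_1,P_2$, such that every $\delta$-achievable pair satisfies
$$R_1+R_2\le C(P_1)+C(P_2)-c_1e^{-c_2\delta}.$$

Theorem 1(a) follows by taking $\delta=C(P_R)$. The exponential form is correct: letting $U$ be $Y$ plus Gaussian noise of variance $D=1/(e^{2\delta}-1)$ gives a total gap of at most $D$.

### Idea of the proof

Suppose user 1 operates near capacity. Then, given $W_2$, the output $Y$ has nearly the largest entropy allowed by its mean-square distance from $X_2$.

Suppose also that the relay can recover $X_1+X_2$. Exponentially many codeword pairs share this sum, and the noise is independent of which pair was sent. We construct a new joint law in which the noise is slightly correlated with that choice. This preserves the law of $Y$. It moves $Y$ toward $X_2$ at first order, but reduces the conditional entropy only at second order. The maximum-entropy bound then forces a rate loss.

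Couplings with constrained information were used for the one-way relay channel in [10]. The inequality and couplings used here are different.

## 2. Preliminaries

From now on, **all entropies and mutual informations are divided by $n$**. For random vectors, write
$$\langle A,B\rangle=\tfrac1n\mathbb E[A\cdot B],\qquad \|A\|^2=\langle A,A\rangle,\qquad \operatorname{mmse}(A|F)=\|A-\mathbb E[A|F]\|^2 .$$
The letters $N,N_0,N_1,\dots$ denote fresh standard Gaussian vectors. In the converse proofs, $o(1)$ refers to $n\to\infty$. Shared randomness, such as a dither, is allowed: condition every argument on it.

We use the following standard facts.

**(F1) Maximum entropy.** Gaussians maximize entropy for a given covariance. In particular, $I(V;V+N|F)\le\frac12\operatorname{mmse}(V|F)$. Also, if $G$ is standard Gaussian, then for any $A$ and any square-integrable $f(A)$,
$$I(A;G)\ge\tfrac12\|\mathbb E[G|A]\|^2\ge\langle f(A),G\rangle-\tfrac12\|f(A)\|^2 .$$

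**(F2) The I-MMSE formula** [12].
$$I(V;\sqrt\tau V+N\mid F)=\tfrac12\int_0^\tau\operatorname{mmse}(V\mid F,\sqrt tV+N)\,dt.$$
The integrand is nonincreasing in $t$.

**(F3) The conditional entropy power inequality.** For $V\in\mathbb R^n$ and $0<\beta\le1$,
$$e^{2I(V;\beta V+N|F)}\ge\beta^2e^{2I(V;V+N|F)}+1-\beta^2 .$$

**(F4) The innovation theorem** [13]. Let $V$ be bounded, let $B$ be an independent standard Brownian motion, and put $\xi_t=tV+B_t$. Then $\xi_t$ is sufficient for $V$ given the path up to time $t$, and $\xi_1-\int_0^1\mathbb E[V|\xi_t]\,dt$ is standard Gaussian.

**(F5) Talagrand's inequality** [14]. For $\nu=\mathcal N(0,sI)$ and any $\mu$, the quadratic Wasserstein distance satisfies $\mathcal W_2(\mu,\nu)^2\le2sD(\mu\|\nu)$.

Fix a sequence of schemes for a $\delta$-achievable tuple, and define
$$g_k=C(P_k)-R_k,\qquad \beta_k=\frac1{1+P_k},\qquad V_k=\beta_k(S-X_k),\qquad P_\Sigma=\sum_kP_k .$$
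Note that $V_k$ is a function of $W_{-k}$. Fano's inequality and data processing give
$$H(W_k|U,W_{-k})=o(1),\qquad H(W_k|Y,W_{-k})=H(W_k|X_k+Z)=o(1).\tag{2}$$
In particular, $g_k\ge0$. Since $I(W;Y)\le C(P_\Sigma)$, we also have
$$H(W_{-k}|Y)=H(W|Y)-o(1)\ge\sum_jR_j-C(P_\Sigma)-o(1).\tag{3}$$

## 3. A recoupling inequality

**Lemma 1.** Let $W-Y-T$ be a Markov chain. Let $\tilde Y$ be any random vector such that $(T,\tilde Y)$ has the same law as $(T,Y)$. Then
$$g_k+o(1)\ge\langle V_k,\tilde Y-Y\rangle+I(W_{-k};Y|T)-I(W_{-k};\tilde Y|T).$$
The $o(1)$ term does not depend on $T$ or $\tilde Y$.

*Proof.* Put $\Delta=I(W_{-k};Y|T)-I(W_{-k};\tilde Y|T)$. By the Markov property,
$$I(W_{-k};\tilde Y)\le I(W_{-k};T)+I(W_{-k};\tilde Y|T)=I(W_{-k};Y)-\Delta .$$
Since $h(\tilde Y)=h(Y)$, this and (2) give
$$h(\tilde Y|W_{-k})\ge h(Y|W_{-k})+\Delta\ge h(Z)+R_k+\Delta-o(1).$$

Since $\|\tilde Y\|=\|Y\|$, we also have
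$$\|\tilde Y-(S-X_k)\|^2=\|X_k+Z\|^2-2\langle S-X_k,\tilde Y-Y\rangle\le(1+P_k)\big(1-2\langle V_k,\tilde Y-Y\rangle\big).$$
Maximum entropy and $\log(1+x)\le x$ therefore give
$$h(\tilde Y|W_{-k})\le h(Z)+C(P_k)-\langle V_k,\tilde Y-Y\rangle .$$
Comparing the two bounds proves the lemma. ∎

Draw $W'$ from the posterior law of $W$ given $Y$, conditionally independently of $(W,U)$. Let $S'$ be the corresponding sum of codewords, and put
$$Z'=Y-S',\qquad m=\operatorname{mmse}(S|Y)\le1 .$$
The triple $(W',Y,U)$ has the same law as $(W,Y,U)$. Hence $Z'$ is standard Gaussian and independent of $W'$. From $\langle S,S'\rangle=\|\mathbb E[S|Y]\|^2=\|S\|^2-m$ we obtain
$$\|S-S'\|^2=2m,\qquad\langle S,Z'\rangle=\langle S-S',Z'\rangle=m.\tag{4}$$

Our first application of Lemma 1 shows that, at high SNR, a nearly optimal scheme that forwards little noise must let the relay estimate the real sum accurately.

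**Lemma 2.** Let $\omega_k=(1+P_k)/(K+P_\Sigma)$ and $\gamma=(K-1)/(K+P_\Sigma)$. Then
$$m\le4\Big(\delta+\sum_k\omega_kg_k+\gamma\sqrt{2m}\Big)+o(1).$$

*Proof.* Take $T=(W',U)$ and put $I_0=I(W;Y|T)$. Draw $\tilde Y$ from the law of $Y$ given $T$, conditionally independently of $W$. Then $I(W_{-k};\tilde Y|T)=0$. Since $T$ contains $U$, (2) gives $I(W_{-k};Y|T)\ge I_0-o(1)$.

Average Lemma 1 over $k$ with weights $\omega_k$. Since $\sum_k\omega_kV_k=\gamma S$,
$$I_0\le\sum_k\omega_kg_k+\gamma\langle S,Y-\mathbb E[Y|T]\rangle+o(1).$$
Because $S'$ is a function of $T$,
$$\langle S,Y-\mathbb E[Y|T]\rangle=\langle S-S',Y-\mathbb E[Y|T]\rangle\le\|S-S'\|\,\|Y-S'\|=\sqrt{2m}.$$

On the other hand, apply (F1) with $G=Z'$ and $f=(S-S')/2$. By (4) and the chain rule,
$$\frac m4\le I(W,T;Z')=I(W';Z')+I(U;Y|W')+I_0\le\delta+I_0+o(1).$$
Combining these bounds proves the lemma. ∎

Our second application correlates the noise with the uncertainty that remains after $W'$ is revealed.

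**Lemma 3.** Let $J_k=I(V_k;V_k+N\mid W')$. Then
$$g_k+o(1)\ge J_k-\langle V_k,Z'\rangle+I(W_{-k};Z'|W').$$

*Proof.* Let $B$ be a fresh Brownian motion, and define
$$\xi_t=tV_k+B_t,\qquad G=\xi_1-\int_0^1\mathbb E[V_k|W',\xi_t]\,dt .$$
By (F4), applied conditionally on $W'$, the vector $G$ is standard Gaussian and independent of $W'$. So Lemma 1 applies with $T=W'$ and $\tilde Y=S'+G$. Here $\tilde Y-Y=G-Z'$.

By (F2),
$$\langle V_k,G\rangle=\int_0^1\operatorname{mmse}(V_k|W',\xi_t)\,dt=2J_k .$$
By data processing and sufficiency,
$$I(W_{-k};\tilde Y|W')\le I(W_{-k};\xi_{[0,1]}|W')=J_k .$$
Substitute these two relations into Lemma 1. ∎

## 4. Proof of Theorem 1(b) and (c)

### The upper bound

Let $R$ be an achievable exchange rate. Put $g=C(P)-R$ and $\beta=1/(1+P)$. By (1), we may take $\delta=g$. The gap of the lattice scheme is
$$g_*=C(P)-\tfrac12\log(\tfrac12+P)=C\Big(\frac1{1+2P}\Big)\le\frac1{4P}.$$
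We must show that $g\ge g_*-3/P^2$. This is immediate if $P\le12$ or $g\ge g_*$, so assume $P>12$ and $g<g_*$.

Lemma 2 gives
$$m\le8g+2\beta\sqrt{2m}+o(1)\le\frac{2+2\sqrt{2m}}P+o(1).$$
Substituting $m\le1$ shows that $m\le5/P<1/2$ for large $n$. Substituting again gives
$$m\le4/P+o(1).\tag{5}$$

Add the two inequalities of Lemma 3 and drop their final, nonnegative terms. Since $V_1+V_2=\beta S$, (4) yields
$$2g+\beta m+o(1)\ge J_1+J_2.\tag{6}$$

By (2), data processing along $W-Y-W'$, and (3),
$$I(X_2;X_2+N|W')\ge H(W_2|W')-o(1)\ge H(W_2|Y)-o(1)\ge2R-C(2P)-o(1).$$
We have $V_1=\beta X_2$ and $\beta^2e^{4R}=e^{-4g}$. Hence (F3) gives
$$e^{2J_1}\ge1+\frac{e^{-4g}}{1+2P}-\beta^2-o(1)\ge e^{2g_*}-\frac{3}{2P^2}-o(1).$$
The last step uses $e^{-4g}\ge1-1/P$.

The logarithm is 1-Lipschitz on $[1,\infty)$, so $J_1\ge g_*-\frac3{4P^2}-o(1)$. The same bound holds for $J_2$. Substituting into (6), using (5), and letting $n\to\infty$, we get
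$$g\ge g_*-\frac3{4P^2}-\frac2{P^2}\ge g_*-\frac3{P^2}.\qquad∎$$

### The lower bound

Put $R_L=\frac12\log(\frac12+P)$. On a fraction $1-\alpha$ of the uplink, use the lattice scheme of [1]. It delivers rate $R_L$ and requires the relay to forward an index of rate $R_L$.

On the remaining fraction $\alpha$, use Gaussian codebooks with standard compress-and-forward [15], with quantization noise of variance $D=P^{-2}$. An index of rate $r=C((1+2P)/D)$ suffices to deliver the rate
$$C\big(P/(1+D)\big)\ge C(P)-D/2.$$

The relay broadcasts both indices as one common message. This is possible when $(1-\alpha)R_L+\alpha r<C(P)$, that is, when $\alpha<g_*/(r-R_L)$. Therefore
$$C_{\rm ex}(P)-R_L\ge\frac{g_*(g_*-D/2)}{r-R_L}.$$
As $P\to\infty$, we have $g_*\sim1/(4P)$ and $r-R_L\sim\log P$. This proves (c). ∎

## 5. Proof of Theorem 2

Implied constants in this section depend only on $K$, $(p_k)$ and $(\lambda_k)$. For each large $P$, we take $n$ large enough that all $o(1)$ terms are at most $P^{-2}$.

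### Converse

Since $C(P_k)-\frac12\log(\lambda_k+P_k)=\frac{1-\lambda_k}{2P_k}+O(P^{-2})$, it suffices to prove
$$\sum_k\lambda_kg_k\ge\sum_k\frac{\lambda_k(1-\lambda_k)}{2P_k}-O\Big(\frac\delta P+\frac1{P^2}\Big).\tag{7}$$
We may assume that every $g_k$ is $O(1/P)$, since otherwise (7) already holds. Lemma 2 and $m\le1$ then give
$$\rho:=m+1/P=O(\delta+1/P).$$

For $u\in\mathbb R^K$, define
$$Q(u)=\min_{c\in\mathbb R}\sum_j(u_j-c)^2P_j=\sum_ju_j^2P_j-\frac{(\sum_ju_jP_j)^2}{P_\Sigma}.$$
For Gaussian inputs, this would be the variance of $\sum_ju_jX_j$ given $S$. It is unchanged when a constant is added to all coordinates of $u$.

**Step 1: an upper bound on conditional variances.** Suppose $u_k=0$ for some $k$. The minimizing $c$ then satisfies $c^2P_k\le Q(u)$. Write
$$\sum_ju_jX_j-cS'=\sum_j(u_j-c)X_j+c(S-S').$$
After centering, the first term on the right has squared norm at most $Q(u)$, by independence. By (4),
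$$\operatorname{mmse}\Big(\sum_ju_jX_j\,\Big|\,W'\Big)\le\big(1+\sqrt{2m/P_k}\big)^2Q(u)\le(1+O(\rho))Q(u).\tag{8}$$

**Step 2: a lower bound on $J_k$.** Fix $k$ and put $F=(W',V_k+N)$. On the subspace $\{u:u_k=0\}$, let $M$ be the matrix of the quadratic form $u\mapsto\operatorname{mmse}(\sum_ju_jX_j|F)$, and let $\Gamma$ be the matrix of $Q$. Write $\mathrm{Id}$ for the identity matrix of size $K-1$.

The matrix $\Gamma$ is $P$ times a fixed positive definite matrix, and $\det\Gamma=(\prod_jP_j)/P_\Sigma$. By (8),
$$\mathrm{Id}+M\preceq(1+O(\rho))\Gamma.\tag{9}$$
By (F1), $J_k=O(1/P)$. Maximum entropy, (2) and (3) give
$$\begin{aligned}
\tfrac12\log\det(\mathrm{Id}+M)&\ge I\big(W_{-k};(X_j+N_j)_{j\ne k}\mid F\big)\\
&\ge H(W_{-k}|W')-J_k-o(1)\\
&\ge\sum_jR_j-C(P_\Sigma)-O(1/P)\\
&\ge\tfrac12\log\det\Gamma-O(1/P).
\end{aligned}$$

Thus the eigenvalues of $\Gamma^{-1/2}(\mathrm{Id}+M)\Gamma^{-1/2}$ have product at least $1-O(1/P)$. By (9), each is at most $1+O(\rho)$. So each is at least $1-O(\rho)$. Since $\mathrm{Id}\preceq O(1/P)\Gamma$, it follows that $M\succeq(1-O(\rho))\Gamma$. Writing $e_k$ for the $k$th unit vector, (F2) now gives
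$$J_k\ge\tfrac12\operatorname{mmse}(V_k|F)\ge\tfrac12\beta_k^2Q(e_k)-O(\rho/P).\tag{10}$$

**Step 3: combining the users.** Put
$$\mu_j=\lambda_j\beta_j,\qquad L_k=\sum_j(\mu_k-\mu_j)X_j.$$
The vector $L_k$ is a function of $W_{-k}$. Apply (F1) to $L_k-\mathbb E[L_k|W']$, recalling that $Z'$ is independent of $W'$. With (8), this gives
$$I(W_{-k};Z'|W')\ge\langle L_k,Z'\rangle-\tfrac12Q(\mu)-O(\rho/P).\tag{11}$$

Direct expansion shows that
$$\sum_k\lambda_k(L_k-V_k)=-\Big(\sum_k(1-\lambda_k)\mu_k\Big)S .$$
By (4), the inner product of this vector with $Z'$ is $O(m/P)$. Insert (10) and (11) into Lemma 3 and average with weights $\lambda_k$:
$$\sum_k\lambda_kg_k\ge\tfrac12\Big(\sum_k\lambda_k\beta_k^2Q(e_k)-Q(\mu)\Big)-O(\rho/P).$$
Finally,
$$\beta_k^2Q(e_k)=\frac1{P_k}-\frac1{P_\Sigma}+O(P^{-2}),\qquad Q(\mu)=\sum_k\frac{\lambda_k^2}{P_k}-\frac1{P_\Sigma}+O(P^{-2}).$$
This proves (7).

### Achievability

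We use [5, Theorem 1 and its proof], with all integer coefficients and the receiver's scaling factor equal to 1. For any $s_1,\dots,s_K>0$, the receiver can reliably decode a sum $\sum_k\tilde t_k$ of lattice points at all positive rates satisfying
$$R_k<\tfrac12\log\frac{s_k^2P_k}{1+\sum_j(s_j-1)^2P_j}.$$
Given the dithers, $\tilde t_k$ is an injective function of $W_k$. These rates are therefore $0$-achievable.

Choose $s_k=1+\lambda_k/P_k$. The weighted sum of the right-hand sides is
$$\sum_k\frac{\lambda_k}2\log P_k+\sum_k\frac{\lambda_k^2}{2P_k}+O(P^{-2})=\sum_k\frac{\lambda_k}2\log(\lambda_k+P_k)+O(P^{-2}).\qquad∎$$

## 6. Proof of Theorem 3

At arbitrary SNR and arbitrary $\delta$, Lemma 2 need not make $m$ small. Instead, we find a fine scale at which $U$ carries little information about the noise, and we apply Lemma 1 at that scale.

Put $g=g_1+g_2$ and $V=(V_1,V_2)$. Define
$$a=C(P_1)+C(P_2)-C(P_1+P_2)>0,\qquad b^2=\beta_1^2P_2+\beta_2^2P_1,\qquad\tau=a/b^2,$$
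so that $\|V\|\le b$. Choose $\theta\in(0,\frac12]$, depending only on $P_1,P_2$, small enough that
$$\varepsilon:=(8+b)\sqrt{\theta(1+b^2)/\tau}\le\beta_1\beta_2a/8 .\tag{12}$$
Let $\ell=\lceil(\delta+1)/\theta\rceil$.

**Step 1: choosing the scale.** Let $B$ be a fresh Brownian motion, and put $Y_s=Y+B_s$. The function $s\mapsto I(U;Y_s|W)$ is nonnegative and nonincreasing. For large $n$, it is at most $\delta+1$. Hence some $\eta\in\{\theta,\theta^2,\dots,\theta^\ell\}$ satisfies
$$I(U;Y_{\theta\eta}\mid W,Y_\eta)=I(U;Y_{\theta\eta}|W)-I(U;Y_\eta|W)\le\theta.\tag{13}$$
Set $\sigma=\sqrt\eta$ and $T=(U,Y_\eta)$. Then $W-Y-T$ is a Markov chain, and
$$I(W;Y|T)\le I(W;Y|Y_\eta)\le h(B_\eta)-h(Z|Z+B_\eta)=C(\eta)\le\eta/2.\tag{14}$$

**Step 2: adding weak side information.** This step is a Gaussian version of the pinning argument; compare [16]. Define
$$\xi_k=\sigma V_k+N_k\quad(k=1,2),\qquad\Xi=(Y,\xi_1,\xi_2),\qquad\Omega_t=\sqrt t\,V+N_0 .$$
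By (14) and (F1), $I(W;\Xi|T)\le\eta(1+b^2)/2$. By (F2) and the chain rule,
$$\int_0^\tau\big[\operatorname{mmse}(V|T,\Omega_t)-\operatorname{mmse}(V|T,\Omega_t,\Xi)\big]\,dt=2I(\Omega_\tau;\Xi|T)\le\eta(1+b^2).$$
Choose $t\in[0,\tau]$ at which the integrand is at most its average. With $\Omega=\Omega_t$ and $F=(T,\Omega)$, we obtain
$$\|\mathbb E[V|F,\Xi]-\mathbb E[V|F]\|^2\le\eta(1+b^2)/\tau.\tag{15}$$
Write $\bar V_k=V_k-\mathbb E[V_k|F]$ and $\bar\xi_k=\sigma\bar V_k+N_k$. The vector $\bar\xi_k$ is a function of $(F,\xi_k)$.

**Step 3: given $F$, the output is nearly Gaussian.** Define
$$d(A,A')^2=\tfrac1n\mathbb E\,\mathcal W_2\big(\mathrm{law}(A|F),\mathrm{law}(A'|F)\big)^2 .$$
This distance satisfies the triangle inequality, and $d(A,A')\le\|A-A'\|$. Put
$$A=(Y-Y_\eta)/\sigma=-B_\eta/\sigma,\qquad A_0=(Y_{\theta\eta}-Y_\eta)/\sigma .$$
Then $\|A-A_0\|=\sqrt\theta$. The vector $A_0$ has law $\mathcal N(0,(1-\theta)I)$ and is independent of $W$. Since $\Omega$ is generated from $W$ with fresh noise, (13) gives
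$$I(A_0;F)\le I(A_0;Y_\eta|W)+I(A_0;U|W,Y_\eta)\le\eta/2+\theta\le3\theta/2 .$$
By (F5), $d(A_0,\sqrt{1-\theta}\,N)\le\sqrt{3\theta}$. Also $d(\sqrt{1-\theta}\,N,N)\le\sqrt\theta$ and $d(N,\bar\xi_k)\le\sigma b\le b\sqrt\theta$. Therefore
$$d(A,N)\le4\sqrt\theta,\qquad d(A,\bar\xi_k)\le(4+b)\sqrt\theta .$$

Using conditional optimal couplings and fresh randomness, construct the following vectors.

* From $(F,Y)$, construct a standard Gaussian $G$, independent of $F$, with $\|A-G\|\le4\sqrt\theta$.
* From $(F,\xi_k)$, construct $A_k$ with the same conditional law as $A$ given $F$, and with $\|A_k-\bar\xi_k\|\le(4+b)\sqrt\theta$.

Set $\tilde Y_k=Y_\eta+\sigma A_k$. Then $(F,\tilde Y_k)$ has the same law as $(F,Y)$.

**Step 4: applying Lemma 1.** Put
$$w=\mathbb E[G|W,F],\qquad r_k=(A_k-\bar\xi_k)-(A-G).$$
Then $\tilde Y_k-Y=\sigma(\bar\xi_k-G+r_k)$ and $\|r_k\|\le(8+b)\sqrt\theta$. Given $(F,\Xi)$, the vector $r_k$ is independent of $W$. So (15) gives
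$$|\langle\bar V_k,r_k\rangle|=|\langle\mathbb E[\bar V_k|F,\Xi],r_k\rangle|\le\sigma\varepsilon .$$
Since $\mathbb E[\tilde Y_k-Y|F]=0$, it follows that
$$\langle V_k,\tilde Y_k-Y\rangle=\langle\bar V_k,\tilde Y_k-Y\rangle\ge\eta\|\bar V_k\|^2-\sigma\langle\bar V_k,w\rangle-\eta\varepsilon.\tag{16}$$

For the information terms,
$$\begin{aligned}
I(W_{-k};Y|T)-I(W_{-k};\tilde Y_k|T)&\ge I(W,\Omega;Y|T)-I(W,\Omega;\tilde Y_k|T)-o(1)\\
&=I(W;Y|F)-I(W;\tilde Y_k|F)-o(1)\\
&\ge I(W;G|F)-I(W;\xi_k|F)-o(1)\\
&\ge\tfrac12\|w\|^2-\tfrac\eta2\|\bar V_k\|^2-o(1).
\end{aligned}\tag{17}$$
The first line uses (2), the fact that $T$ contains $U$, and $I(\Omega;Y|W,T)=0$. The second uses $I(\Omega;Y|T)=I(\Omega;\tilde Y_k|T)$. The third is data processing, and the fourth is (F1).

Lemma 1, (16) and (17) give
$$g_k+o(1)\ge\tfrac12\|\sigma\bar V_k-w\|^2-\eta\varepsilon .$$
The vector $w$ is the same for both users. Adding the two inequalities and using the parallelogram law, we get
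$$g+o(1)\ge\frac\eta4\|\bar V_1-\bar V_2\|^2-2\eta\varepsilon.\tag{18}$$

**Step 5: $\bar V_1$ and $\bar V_2$ are far apart.** Given $(Y,\Omega)$, the posterior law of the messages has the form
$$\pi(i,j)=f_1(i)f_2(j)\,e^{-x_1(i)\cdot x_2(j)},\qquad f_1,f_2>0 .$$
Let $\pi^\otimes$ be the product of its marginals. Functions of $i$ alone or of $j$ alone have the same mean under $\pi$ and $\pi^\otimes$. Hence
$$D(\pi\|\pi^\otimes)+D(\pi^\otimes\|\pi)=\mathbb E_{\pi^\otimes}[X_1\cdot X_2]-\mathbb E_\pi[X_1\cdot X_2].$$
Let $X_k^\circ=X_k-\mathbb E[X_k|Y,\Omega]$. Averaging the last identity and dividing by $n$ gives
$$-\langle X_1^\circ,X_2^\circ\rangle\ge I(W_1;W_2|Y,\Omega).$$
By (2), (3) and (F1),
$$I(W_1;W_2|Y,\Omega)\ge H(W|Y)-I(W;\Omega|Y)-o(1)\ge a-g-\frac{\tau b^2}2-o(1)=\frac a2-g-o(1).$$

Given $Y$, the variable $T$ is independent of $(W,\Omega)$. Therefore
$$\begin{aligned}
\|\bar V_1-\bar V_2\|^2&\ge\operatorname{mmse}(V_1-V_2|Y,\Omega)=\|\beta_1X_2^\circ-\beta_2X_1^\circ\|^2\\
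&\ge-4\beta_1\beta_2\langle X_1^\circ,X_2^\circ\rangle\ge4\beta_1\beta_2\Big(\frac a2-g\Big)-o(1).
\end{aligned}$$

Substitute this into (18), and use (12) and $\eta\beta_1\beta_2\le1$. We obtain
$$2g+o(1)\ge\eta\beta_1\beta_2a/4\ge\theta^\ell\beta_1\beta_2a/4 .$$
Letting $n\to\infty$ gives
$$g\ge\frac{\beta_1\beta_2a}{8}\,\theta^{\,1+(\delta+1)/\theta},$$
which has the form $c_1e^{-c_2\delta}$. ∎

## 7. What remains open

The exact value of $C_{\rm ex}(P)$ at fixed $P$ is still unknown. At high SNR, Theorem 1 places its excess over the lattice rate between the orders $P^{-2}/\log P$ and $P^{-2}$.

The converses concern the two-phase model of [1] and the computation model of [4], in which each codeword depends only on its sender's message and any shared randomness. They do not cover interactive protocols in which users adapt their transmissions to earlier relay broadcasts.
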